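\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\numberwithin{equation}{section}

\title{On the non-discreteness of the Dirichlet and Neumann spectra\\ of the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the spectrum of the $p$-Laplacian on a smooth bounded domain need not be discrete. For every $1<p<2$ and $N\ge3$, the Dirichlet and the Neumann spectrum of a ball in $\R^N$ both have infinitely many finite accumulation points. Accumulation also occurs in cubes for $1<p\le 3/2$ and, for the sublinear Lane--Emden eigenvalues of the Laplacian, already in the disc. The proof starts from an eigenfunction that vanishes to high order on an axis of symmetry. Adding small local constants near the axis lowers its Rayleigh quotient in arbitrarily many independent directions, and a Borsuk--Ulam argument turns these directions into eigenvalues.

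\medskip
\noindent\textbf{Mathematics Subject Classification:} (primary) 35P30, 35J92, (secondary) 58E05, 35B06, 47J10.
\end{abstract}

\section{Introduction}

We study the eigenvalue problem
\begin{equation}\label{P}
-\Delta_p u=\lambda|u|^{q-2}u\quad\text{in }\Omega,\qquad \norm{u}_q=1,
\end{equation}
in a bounded Lipschitz domain $\Omega\subset\R^N$, where $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ and $1<q\le p$. We take $X=W^{1,p}_0(\Omega)$ for Dirichlet conditions and $X=W^{1,p}(\Omega)$ for Neumann conditions. A number $\lambda$ is an \emph{eigenvalue} if some $u\in X$ with $\norm u_q=1$ satisfies
\begin{equation}\label{weak}
\int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla\psi=\lambda\int_\Omega|u|^{q-2}u\psi\qquad\text{for all }\psi\in X.
\end{equation}
The set of eigenvalues is the \emph{spectrum}. It consists of the critical values of
\[
R(v):=\frac{\norm{\nabla v}_p^p}{\norm v_q^p},\qquad v\in X\setminus\{0\}.
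\]

The classical case is $q=p$. There the lowest eigenvalue is isolated, and Ljusternik--Schnirelmann theory gives a sequence of \emph{variational} eigenvalues tending to $+\infty$; see \cite{An,GP,Le}. On an interval the spectrum is explicit and discrete \cite{DM}. For $N\ge2$ and $p\ne2$, it is a long-standing open question whether the spectrum is discrete, even in a ball; see Lindqvist's notes \cite{Li}.

The closest earlier results that we know are the following. Binding and Rynne \cite{BR} found non-variational eigenvalues for a periodic one-dimensional problem with a potential. A recent preprint of Bobkov \cite{Bo} obtains non-variational Dirichlet eigenvalues in certain rectangles for $p$ close to $2$. For $q<p$, Brasco and Franzina \cite{BF1} built an open set with infinitely many components whose spectrum is not discrete, and discreteness on regular domains is among the problems raised in \cite{BF2}. We are not aware of an earlier example of a finite accumulation point for $q=p$ in a bounded Lipschitz domain.

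Our examples have dihedral symmetry. Write $x=(y,z)\in\R^2\times\R^{N-2}$ and $y=r(\cos\theta,\sin\theta)$. For an integer $k\ge2$, let
\[
\alpha:=\frac{\pi}{2k},\qquad W:=\{r>0,\ |\theta|<\alpha\},\qquad \Gamma:=\{y=0\},
\]
and let $\G$ be the group of order $2k$ generated by the reflections in the two faces of the wedge $W$. We call $\Omega$ \emph{$k$-symmetric} if, after a rigid motion, it is invariant under $\G$ and meets the axis $\Gamma$. A function $v$ is \emph{odd} if $v\circ g=(\det g)v$ for all $g\in\G$, and \emph{even} if $v\circ g=v$ for all $g\in \G$. The number
\begin{equation}\label{lstar}
\lambda_*=\lambda_*(k):=\min\{R(v):\ v\in X\setminus\{0\}\text{ is odd}\}
\end{equation}
is an eigenvalue. Eigenvalues of this kind have been studied in balls in \cite{ADS,BD}. The main theorem says that $\lambda_*$ is often not isolated.

\begin{theo}\label{main}
Let $N\ge3$ and $1<q=p<2$. Let $\Omega$ be $k$-symmetric, with
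\begin{equation}\label{star}
\Big(1-\frac1k\Big)^2>\frac{p^2(p-1)}{2\big(1+(p-1)^2\big)}.
\end{equation}
Then, for Dirichlet as well as for Neumann conditions, $\lambda_*$ is the limit of a strictly increasing sequence of eigenvalues.
\end{theo}

The right-hand side of \eqref{star} increases from $0$ to $1$ as $p$ goes from $1$ to $2$. So for each $p<2$ the condition holds for all large $k$, and for each $k\ge2$ it holds for $p$ near $1$.

\begin{coro}\label{examples}
Let $N\ge3$ and $q=p$, with either boundary condition.
\begin{itemize}
\item[(i)] For every $1<p<2$, the spectrum of a ball has infinitely many finite accumulation points.
\item[(ii)] The spectrum of a cube is not discrete if $1<p\le3/2$.
\item[(iii)] The spectrum of every rectangular box and of every ellipsoid is not discrete if $1<p\le 13/10$.
\end{itemize}
In each case, infinitely many eigenvalues are not variational.
\end{coro}

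The method also applies to the sublinear Lane--Emden problem for the Laplacian, and there it works in the plane too.

\begin{theo}\label{LE}
Let $N\ge2$, $p=2$ and $1<q<2$. If $\Omega$ is $k$-symmetric with $k>2/(2-q)$, then the conclusion of Theorem~\ref{main} holds. In particular, the spectrum of a disc or a ball has infinitely many finite accumulation points.
\end{theo}

Our argument has a parallel in the treatment of the endpoint $p=q=1$ by McCurdy, Salda\~na and Schiera \cite{MSS}. Building on Parini and Weth \cite{PW}, they work with the constraint
\[
\big||\{u>0\}|-|\{u<0\}|\big|\le|\{u=0\}|,
\]
which describes the effect of adding a constant to $u$ \cite[Lemma 2.2]{MSS}. The gradient does not change, while $t\mapsto\norm{u+t}_1$ has a corner at $t=0$ whose size is proportional to $|\{u=0\}|$. They also show that eigenfunctions of the $1$-Laplacian can vanish on sets of positive measure \cite[Theorem 1.6]{MSS}.

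For $1<q<2$, a zero of high order can replace a zero set of positive measure. If $|u|^{q-2}$ is not integrable, adding a constant $t$ increases $\norm u_q^q$, beyond the linear term, by much more than $t^2$. We show that the odd ground state has this property near every point of $\Gamma\cap\Omega$. The constant then has to be cut off along $\Gamma$. This is delicate for $p<2$, because $|\nabla u|^{p-2}$ is singular there as well. We prove that the cost of the cut-off is only a small fraction of the gain.

The loss of convexity caused by the term $-|u|^p$ for $p<2$ was used in \cite{FHTT} to disprove uniqueness for equations with a forcing term. Our topological step is a variant of Clark's theorem \cite{Cl,Ka}, in which the origin is replaced by the odd ground state and the antipodal map by a reflection. The cases $q=p>2$, and $q=p$ with $N=2$, are not covered and remain open.

Section~\ref{sec:var} reduces both theorems to the construction of local perturbations. Section~\ref{sec:axis} describes the odd ground state near the axis. The perturbations are built in Section~\ref{sec:pert}, and Section~\ref{sec:ex} treats the explicit domains.

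\subsection{Notation}

From now on $1<q\le p\le2$ and $\Omega$ is $k$-symmetric. The letters $c,C$ denote positive constants that may change from line to line. Let $Z$ be the union of the $k$ mirrors of $\G$, and let $\hat x$ be the point of $\overline W$ in the $\G$-orbit of $x$. The folding map $x\mapsto\hat x$ is $1$-Lipschitz and fixes $\overline W$.

In $W$ we use the coordinates
\[
s=s(x):=y_1-|y_2|\cot\alpha,\qquad x':=(y_2,z).
\]
The map $x\mapsto(s,x')$ from $W$ onto $(0,\infty)\times\R^{N-1}$ is bi-Lipschitz and preserves measure. The function $s$ is concave, $s(x+te_1)=s(x)+t$, and $\dist(x,Z)=s(x)\sin\alpha$ in $W$.

\section{Variational framework and an accumulation criterion}\label{sec:var}

\subsection{Preliminaries}

For $\ell\in(1,2]$, for vectors or scalars $\xi,\zeta$, and for $\sigma,\tau\ge0$, set
\[
D_\ell(\xi,\zeta):=|\xi+\zeta|^\ell-|\xi|^\ell-\ell|\xi|^{\ell-2}\xi\cdot\zeta,\qquad
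F_\ell(\sigma,\tau):=\tau^2(\sigma+\tau)^{\ell-2},
\]
with $F_\ell(0,0)=0$. The Hessian of $|\xi|^\ell$ has eigenvalues between $\ell(\ell-1)|\xi|^{\ell-2}$ and $\ell|\xi|^{\ell-2}$. Taylor's formula therefore gives the standard bounds
\begin{equation}\label{DF}
c_\ell F_\ell(|\xi|,|\zeta|)\le D_\ell(\xi,\zeta)\le C_\ell F_\ell(|\xi|,|\zeta|).
\end{equation}
The function $F_\ell$ is nonincreasing in $\sigma$ and nondecreasing in $\tau$, and
\begin{equation}\label{Fprop}
F_\ell(\sigma,M\tau)\le M^2F_\ell(\sigma,\tau)\quad(M\ge1),\qquad F_\ell(\sigma,\tau)\le\tau^2\sigma^{\ell-2}\quad(\sigma>0).
\end{equation}

Weak solutions of \eqref{P} are locally $C^{1,\gamma}$. By Schauder theory they are $C^2$ near points where $u\neq0$ and $\nabla u\ne0$. We need the following quantitative form of the local bound, the Harnack inequality \cite{Tr} and the gradient estimate \cite{DB,To}.

\begin{lemma}\label{interior}
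Let $0\le\mu\le1$ and let $v$ be a weak solution of $-\Delta_pv=\mu|v|^{p-2}v$ in $B_2$. There is $\gamma=\gamma(N,p)>0$ such that, for every $\kappa>0$,
\[
\norm v_{C^{1,\gamma}(B_1)}\le C(N,p,\kappa)\Big(\int_{B_2}|v|^\kappa\Big)^{1/\kappa}.
\]
If $v\ge0$, then also $\norm v_{C^{1,\gamma}(B_1)}\le C(N,p)\,v(0)$.
\end{lemma}

We also use a theorem of Lewis and Nystr\"om.

\begin{theo}[Lemma 4.28 in \cite{LN}]\label{LN}
Let $O$ be a bounded Lipschitz domain, let $w\in\partial O$, and let $\varrho>0$ be small. Let $U$ be positive and $p$-harmonic in $O\cap B_{2\varrho}(w)$, and let it vanish continuously on $\partial O\cap B_{2\varrho}(w)$. Then
\[
C^{-1}\frac{U(x)}{\dist(x,\partial O)}\le|\nabla U(x)|\le C\frac{U(x)}{\dist(x,\partial O)}\qquad\text{in }O\cap B_{\varrho/C}(w),
\]
where $C$ depends only on $p$, $N$ and the Lipschitz constant of $O$.
\end{theo}

Half-spaces and wedges are invariant under dilations about a suitable boundary point. Applying Theorem~\ref{LN} to dilates of $U$, we obtain the only consequence that we need.

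\begin{coro}\label{nocrit}
Let $O$ be a half-space or a translate of $W$. If $U$ is positive and $p$-harmonic in $O$ and vanishes continuously on $\partial O$, then $\nabla U\ne0$ everywhere in $O$.
\end{coro}

\subsection{The odd ground state}

\begin{lemma}\label{ground}
The minimum $\lambda_*$ in \eqref{lstar} is positive. It is attained by an odd function $u$ which has $\norm u_q=1$, satisfies \eqref{weak} with $\lambda=\lambda_*$, and is positive in $\Omega\cap W$.
\end{lemma}

\begin{proof}
The direct method gives a minimizer $v$ with $\norm v_q=1$. We have $\lambda_*>0$ because nonzero constants are not odd. Since $v$ has zero trace on the mirrors, the odd extension $u$ of $|v|$ from $\Omega\cap W$ lies in $X$ and is also a minimizer. Thus \eqref{weak} holds for odd $\psi$. Neither side of \eqref{weak} changes when $\psi$ is replaced by $(\det g)\psi\circ g$. Averaging over $g\in\G$ gives \eqref{weak} for all $\psi$.

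The set $\Omega\cap W$ is connected. Indeed, a path in $\Omega$ can be folded into $\Omega\cap\overline W$ and then translated slightly in the direction $e_1$. Positivity now follows from the strong minimum principle for $p$-superharmonic functions.
\end{proof}

In the rest of the paper, $u$ denotes this function.

\subsection{The criterion}

We call a function $\varphi$ \emph{destabilizing} if it is even and Lipschitz, has compact support in $\Omega$, and satisfies
\begin{equation}\label{destab}
\int_\Omega D_p(\nabla u,t\nabla\varphi)<\lambda_*\int_\Omega D_q(u,t\varphi)\qquad\text{for all sufficiently small }t\ne0.
\end{equation}

\begin{prop}\label{criterion}
Suppose that for every $m$ there are $m$ destabilizing functions with pairwise disjoint supports. Then $\lambda_*$ is the limit of a strictly increasing sequence of eigenvalues.
\end{prop}

\begin{proof}
Let $Y\subset X$ be the closed subspace of functions invariant under the rotations in $\G$. Fix a reflection $g_0\in\G$ and set $Tv:=-v\circ g_0$. Then $T$ is a linear isometric involution of $Y$ that preserves $R$. Its fixed points are exactly the odd functions.

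\medskip
\underline{\textit{Step 1.} Spheres below the level $\lambda_*$.}
Let $\varphi_1,\dots,\varphi_m$ be destabilizing with disjoint supports, and let $v_t:=u+\sum_jt_j\varphi_j$ for $t\in\R^m$. Then $v_t\in Y\setminus\{0\}$ and $Tv_t=v_{-t}$. Since $u$ is odd and $\varphi_j$ is even,
\[
\int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi_j=\int_\Omega|u|^{q-2}u\varphi_j=0.
\]
Using that the supports are disjoint, that $D_q\ge0$ and that $p/q\ge1$, we get
\begin{equation}\label{sphere}
R(v_t)=\frac{\lambda_*+\sum_j\int_\Omega D_p(\nabla u,t_j\nabla\varphi_j)}{\big(1+\sum_j\int_\Omega D_q(u,t_j\varphi_j)\big)^{p/q}}<\lambda_*\qquad\text{for all small }t\ne0.
\end{equation}

\underline{\textit{Step 2.} An unconstrained functional.}
On $X$ define
\[
K(v):=\norm v_q^p,\qquad E(v):=\norm{\nabla v}_p^p+K(v),\qquad \Phi(v):=\tfrac12E(v)^2-K(v).
\]
The functional $\Phi$ is $C^1$ and $T$-invariant. It is coercive, because $K\le E$ and $E^{1/p}$ is an equivalent norm. It is weakly lower semicontinuous, because $X$ embeds compactly into $L^q(\Omega)$.

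Let $e(\lambda):=-\frac12(1+\lambda)^{-2}$, which is increasing. For $v\ne0$,
\begin{equation}\label{ray}
\min_{\tau>0}\Phi(\tau v)=e(R(v)),\qquad\text{attained at }\tau(v):=\big(K(v)/E(v)^2\big)^{1/p}.
\end{equation}
By averaging over the rotations in $\G$, a critical point of $\Phi|_Y$ is a critical point of $\Phi$ on $X$. If $v\ne0$ is such a point, then $E(v)E'(v)=K'(v)$. Hence $v/\norm v_q$ is an eigenfunction with eigenvalue $R(v)$, and $\Phi(v)=e(R(v))$.

The Palais--Smale condition holds for $\Phi|_Y$ at negative levels. Indeed, a Palais--Smale sequence is bounded, so we may assume $v_n\rightharpoonup v$ in $Y$ and $v_n\to v$ in $L^q$. Moreover $E(v_n)\ge K(v_n)\ge-\Phi(v_n)\ge c>0$ for large $n$. Testing $\Phi'(v_n)$ with $v_n-v$ gives $\int_\Omega|\nabla v_n|^{p-2}\nabla v_n\cdot\nabla(v_n-v)\to0$. It is well known that this implies $\nabla v_n\to\nabla v$ in $L^p$.

\medskip
\underline{\textit{Step 3.} Conclusion.}
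Suppose that there is no eigenvalue in $[\lambda_*-\delta,\lambda_*)$ for some $\delta\in(0,\lambda_*)$. Put $c_0:=e(\lambda_*-\delta)$. By Step 2, $\Phi|_Y$ has no critical value in $[c_0,e(\lambda_*))$.

The set $S_0:=\{v\in Y:\Phi(v)\le c_0\}$ is weakly compact. By \eqref{lstar} and \eqref{ray} it contains no odd function, so $v\ne Tv$ on $S_0$. By weak compactness there are finitely many $f_1,\dots,f_n\in Y^*$ such that
\[
L(v):=\big(f_1(v-Tv),\dots,f_n(v-Tv)\big)\ne0\qquad\text{for all }v\in S_0.
\]
Note that $L(Tv)=-L(v)$.

Apply Step 1 with $m=n+1$. For small $\varepsilon>0$, define $\Psi:\mathbb S^n\to Y$ by $\Psi(t):=\tau(v_{\varepsilon t})\,v_{\varepsilon t}$. This map is continuous and $\Psi(-t)=T\Psi(t)$. By \eqref{sphere}, \eqref{ray} and compactness, $\Phi\circ\Psi\le c_1$ for some $c_1\in(c_0,e(\lambda_*))$.

There is no critical value in $[c_0,c_1]$. The equivariant deformation lemma \cite[Lemma 3.1]{Wi} therefore gives a continuous map $\eta:\{v\in Y:\Phi(v)\le c_1\}\to S_0$ that commutes with $T$. (It is obtained from the flow of a pseudo-gradient field $V$, after replacing $V$ by $\frac12(V+T\circ V\circ T)$.) Then $L\circ\eta\circ\Psi$ is a continuous map from $\mathbb S^n$ to $\R^n\setminus\{0\}$ that changes sign under $t\mapsto-t$. This contradicts the Borsuk--Ulam theorem.
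\end{proof}

\section{Asymptotic analysis near the axis}\label{sec:axis}

Throughout this section we fix a point $x_0=(0,z_0)\in\Omega\cap\Gamma$.

\subsection{The order of vanishing}

The barrier below is a perturbation of the separable $p$-harmonic functions of Krol' \cite{Kr} and Aronsson \cite{Ar}. For $p=2$, the exponent $2/(2-q)$ is familiar from the work of Soave and Terracini \cite{ST} on nodal sets of sublinear equations.

\begin{lemma}\label{decay}
Under the assumptions of Theorem~\ref{main} or Theorem~\ref{LE}, let $\beta:=2/(2-q)$. Then $|u|\le Cr^\beta$ near $x_0$. Equivalently,
\begin{equation}\label{sing}
|u|^{q-2}\ge c\,r^{-2}\qquad\text{a.e. near }x_0.
\end{equation}
\end{lemma}

\begin{proof}
\underline{\textit{Step 1.} A planar profile.}
Let $\omega(\vartheta):=\cos^2\vartheta+(p-1)\sin^2\vartheta$. For $b>1$ put $\gamma_b:=(p-1)(b-1)$ and
\[
I(b):=\int_{-\pi/2}^{\pi/2}\frac{d\vartheta}{1+\gamma_b/\omega(\vartheta)}=\pi\left(1-\frac{\gamma_b}{\sqrt{(1+\gamma_b)(p-1+\gamma_b)}}\right).
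\]
If $q=p$, then
\[
\gamma_\beta=\frac{p(p-1)}{2-p},\qquad 1+\gamma_\beta=\frac{1+(p-1)^2}{2-p},\qquad p-1+\gamma_\beta=\frac{2(p-1)}{2-p},
\]
so \eqref{star} says exactly that $I(\beta)>\pi/k$. If $p=2$, then $I(\beta)=\pi/\beta>\pi/k$. In both cases we can fix $b>\beta$ with $I(b)>\pi/k=2\alpha$.

The solution of $\vartheta'=1+\gamma_b/\omega(\vartheta)$ with $\vartheta(0)=0$ then satisfies $|\vartheta(\theta)|<\pi/2$ for $|\theta|\le\alpha$. Set
\[
h(\theta):=\exp\Big(-\int_0^\theta\tan\vartheta\Big),\qquad\rho_0(y):=r\,h(\theta).
\]
The function $h$ is smooth and positive on $[-\alpha,\alpha]$, and $h''+h=h(1-\vartheta')/\cos^2\vartheta<0$. In the polar frame,
\[
\nabla\rho_0=h\,(e_r-\tan\vartheta\,e_\theta),\qquad \nabla^2\rho_0=\frac{h''+h}{r}\,e_\theta\otimes e_\theta\le0.
\]
Write $\mathcal Lf:=\Delta f+(p-2)|\nabla f|^{-2}\nabla^2f(\nabla f,\nabla f)$, so that $\Delta_pf=|\nabla f|^{p-2}\mathcal Lf$. Then
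\begin{equation}\label{Lrho}
\mathcal L\rho_0=\frac{h''+h}{r}\,\omega(\vartheta)=-\gamma_b\frac{|\nabla\rho_0|^2}{\rho_0}.
\end{equation}

\underline{\textit{Step 2.} The barrier.}
Take $r_0\in(0,1)$ small, with $B_{4r_0}(x_0)\subset\Omega$. For $|\bar z-z_0|\le r_0$ and $\delta\in(0,1)$, let
\[
\mathcal C:=\{x\in W:\ r<r_0,\ |z-\bar z|<r_0\},\qquad\rho:=\rho_0(y)+|z-\bar z|^2+\delta.
\]
If $N=2$, the variable $z$ is absent. In $\mathcal C$ we have $cr\le\rho\le C$ and $c\le|\nabla\rho|\le C$, with constants independent of $r_0,\bar z,\delta$. Since $p\le2$, $\nabla^2\rho_0\le0$ and $|\nabla\rho|\ge|\nabla\rho_0|$, we also have
\[
\mathcal L\rho\le\mathcal L\rho_0+2N,\qquad\frac{|\nabla\rho|^2}{\rho}\le\frac{|\nabla\rho_0|^2}{\rho_0}+4.
\]
Together with \eqref{Lrho} and $\gamma_b>\gamma_\beta$, this gives $\mathcal L\rho+\gamma_\beta|\nabla\rho|^2/\rho\le-c/r+C$. Hence, if $r_0$ is small,
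\begin{equation}\label{barrier}
-\Delta_p(\rho^\beta)=-\big(\beta\rho^{\beta-1}\big)^{p-1}|\nabla\rho|^{p-2}\Big(\mathcal L\rho+\gamma_\beta\frac{|\nabla\rho|^2}{\rho}\Big)\ge\frac cr\,\rho^{(\beta-1)(p-1)}\qquad\text{in }\mathcal C.
\end{equation}

\underline{\textit{Step 3.} Comparison.}
Let $M:=\max_{\overline{\mathcal C}}u/\rho^\beta>0$. We claim that $M$ is bounded independently of $\delta$ and $\bar z$.

The maximum is not attained on $\partial W$, where $u=0$. On the rest of $\partial\mathcal C$ we have $\rho\ge c(r_0)>0$, so the claim holds if it is attained there. Suppose that it is attained at a point of $\mathcal C$. There $u>0$ and $\nabla u=M\nabla(\rho^\beta)\ne0$, so $u$ is $C^2$ nearby and $\nabla^2u\le M\nabla^2(\rho^\beta)$ at the point. By \eqref{barrier},
\[
\lambda_*(M\rho^\beta)^{q-1}=-\Delta_pu\ge\frac cr\,M^{p-1}\rho^{(\beta-1)(p-1)}.
\]
If $q=p$, this reads $\lambda_*r\rho^{p-1}\ge c$, which is impossible for small $r_0$. If $p=2$, it reads $M^{2-q}\le Cr/\rho\le C$. This proves the claim.

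Letting $\delta\to0$ and taking $z=\bar z$, we find $u(y,\bar z)\le C\rho_0(y)^\beta$ in $W$ near $x_0$. The lemma follows because $u$ is odd.
\end{proof}

\subsection{The size of the gradient}

\begin{lemma}\label{gradient}
Let $q=p$. There are a neighborhood $\mathcal U\subset\Omega$ of $x_0$ and a constant $A\ge1$ such that
\begin{equation}\label{fund}
\frac{u}{As}\le|\nabla u|\le\frac{Au}{s}\qquad\text{in }\mathcal U\cap W.
\end{equation}
\end{lemma}

\begin{proof}
\underline{\textit{Step 1.} The upper bound and a growth estimate.}
For $x\in W$ close to $x_0$, the function $u$ is positive in the ball of center $x$ and radius $s(x)\sin\alpha$. After rescaling, the last assertion of Lemma~\ref{interior} gives $|\nabla\log u|\le A_0/s$ for some $A_0\ge1$.

Let $x,\tilde x\in W$ be close to $x_0$, with $|x-\tilde x|\le d$ and $d$ small. Join them by the polygonal path through $x+de_1$ and $\tilde x+de_1$. On the middle segment $s\ge d$, by concavity. Integrating $|\nabla\log u|$ along the path, we obtain
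\begin{equation}\label{growth}
u(x)\le e^{A_0}\Big(1+\frac d{s(x)}\Big)^{A_0}\Big(1+\frac d{s(\tilde x)}\Big)^{A_0}u(\tilde x).
\end{equation}

\underline{\textit{Step 2.} The lower bound.}
If it fails, there are points $x_j\in W$ with $x_j\to x_0$ and $s_j|\nabla u(x_j)|/u(x_j)\to0$, where $s_j:=s(x_j)\to0$. Define
\[
u_j(\xi):=\frac{u(x_j+s_j\xi)}{u(x_j)},\qquad W_j:=\frac{W-x_j}{s_j},\qquad Z_j:=\frac{Z-x_j}{s_j}.
\]
Then $u_j(0)=1$ and $\nabla u_j(0)\to0$. For each $\varrho>0$ and large $j$, we have $-\Delta_pu_j=\lambda_*s_j^p|u_j|^{p-2}u_j$ in $B_\varrho$.

For any $x$ we have $|u(x)|=u(\hat x)$, $|\hat x-x_j|\le|x-x_j|$ and $s(\hat x)\ge\dist(x,Z)$. So \eqref{growth}, with $\tilde x=x_j$ and $d=\varrho s_j$, yields
\[
|u_j(\xi)|\le C_\varrho\Big(1+\frac{1}{\dist(\xi,Z_j)}\Big)^{A_0}\qquad\text{for }\xi\in B_\varrho\setminus Z_j.
\]
As $Z_j$ is a union of $k$ hyperplanes, $\int_{B_\varrho}|u_j|^\kappa$ is bounded for $\kappa=1/(2A_0)$. By Lemma~\ref{interior}, a subsequence of $(u_j)$ converges in $C^1_{\rm loc}(\R^N)$ to a $p$-harmonic function $U$ with $U(0)=1$ and $\nabla U(0)=0$.

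Each $W_j$ is an intersection of two half-spaces with fixed normals, and $\dist(0,\partial W_j)=\sin\alpha$. Along a further subsequence, $W_j$ converges to a set $O\ni0$ that is a half-space or a translate of $W$. We have $U\ge0$ in $O$ and $U=0$ on $\partial O$, and $U>0$ in $O$ by the minimum principle. Now $\nabla U(0)=0$ contradicts Corollary~\ref{nocrit}.
\end{proof}

\begin{remark}
For the Dirichlet problem in a convex domain, Theorem~\ref{LN} can be avoided. In that case $u$ is the first eigenfunction of the convex set $\Omega\cap W$. It is log-concave by Sakaguchi's theorem \cite{Sa} and approximation by smooth convex sets. So $U$ is log-concave in $O$, and a critical point would be an interior maximum, which is impossible.
\end{remark}

\section{Construction of destabilizing functions}\label{sec:pert}

\subsection{The case $q=p<2$}

\begin{prop}\label{local}
Under the assumptions of Theorem~\ref{main}, every neighborhood of a point $x_0\in\Omega\cap\Gamma$ contains the support of a destabilizing function.
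\end{prop}

\begin{proof}
We may assume that the neighborhood is a ball centered at $x_0$ and contained in the set $\mathcal U$ of Lemma~\ref{gradient}. Fix $a\in(0,1/A)$ so small that this ball contains the closure of
\[
\mathcal B:=\{x\in W:\ s<2a,\ |x'-x_0'|<a\}.
\]
Fix an integer $n\ge A^2+1$. On $\overline W$ define
\[
\chi(x'):=\Big(1-\frac{|x'-x_0'|}{a}\Big)^+,\qquad\varphi:=\chi(x')^n\min\Big\{1,\Big(2-\frac sa\Big)^+\Big\},
\]
and extend $\varphi$ by $\varphi(x):=\varphi(\hat x)$. Then $\varphi$ is even, Lipschitz and supported in the given ball. In $\mathcal B$ we have $|\nabla\varphi|\le C_0\chi^{n-1}$ for some $C_0\ge1$, and $\varphi=\chi^n$ where $s\le a$.

For $t\ne0$, define the cost and the gain by
\[
P(t):=\int_{\mathcal B}F_p(|\nabla u|,|t||\nabla\varphi|),\qquad Q(t):=\int_{\mathcal B}F_p(u,|t|\varphi).
\]
By symmetry and \eqref{DF}, it suffices to prove that $P(t)/Q(t)\to0$ as $t\to0$.

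\medskip
\underline{\textit{Step 1.} The gain is larger than quadratic.}
The function $\varphi$ is bounded below by a positive constant near $x_0$, and $r^{-2}$ is not integrable in $W$ near $x_0$. By monotone convergence and \eqref{sing},
\begin{equation}\label{gain}
\frac{Q(t)}{t^2}=\int_{\mathcal B}\varphi^2(u+|t|\varphi)^{p-2}\longrightarrow\int_{\mathcal B}\varphi^2u^{p-2}=+\infty\qquad\text{as }t\to0.
\end{equation}

\underline{\textit{Step 2.} The cost close to the mirrors.}
Fix $\Lambda\ge1$ and a point $x'$ with $\chi=\chi(x')>0$. Let $w(s)$ be the value of $u$ at the point with coordinates $(s,x')$. The upper bound in \eqref{fund} gives
\begin{equation}\label{doubling}
w(\tilde s)\le(\tilde s/s)^Aw(s)\qquad\text{for }0<s\le\tilde s\le2a.
\end{equation}
Set
\[
L:=\Lambda\chi^{-2}\ge1,\qquad s_L:=aL^{-A}.
\]
For $s\le s_L$ we have $Ls\le a$ and $As\le L^{-A}$. The lower bound in \eqref{fund} and \eqref{doubling} then give
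\[
|\nabla u|(s,x')\ge\frac{w(s)}{As}\ge L^Aw(s)\ge w(Ls).
\]
By the monotonicity of $F_p$ and \eqref{Fprop},
\[
F_p(|\nabla u|,|t||\nabla\varphi|)\le F_p\big(w(Ls),C_0|t|\chi^{n-1}\big)\le C_0^2\chi^{-2}F_p\big(w(Ls),|t|\chi^n\big).
\]
We integrate over $(0,s_L)$ and substitute $\tilde s=Ls$. Since $\chi^{-2}/L=1/\Lambda$, we obtain
\begin{equation}\label{near}
\int_0^{s_L}F_p(|\nabla u|,|t||\nabla\varphi|)\,ds\le\frac{C_0^2}{\Lambda}\int_0^aF_p\big(w(\tilde s),|t|\chi^n\big)\,d\tilde s.
\end{equation}

\underline{\textit{Step 3.} The remaining cost.}
The set $\{s=2a,\ |x'-x_0'|\le a\}$ is a compact subset of $\Omega\cap W$, so $w(2a)\ge c$ uniformly in $x'$. By \eqref{doubling}, $w(s)\ge cs^A$. For $s_L\le s<2a$, \eqref{fund} then gives
\[
|\nabla u|\ge cs^{A-1}\ge cs_L^{A-1}\ge c_\Lambda\chi^{2A^2}.
\]
By \eqref{Fprop} and the choice of $n$,
\begin{equation}\label{far}
F_p(|\nabla u|,|t||\nabla\varphi|)\le C_\Lambda t^2\chi^{2n-2-2A^2(2-p)}\le C_\Lambda t^2\qquad\text{for }s_L\le s<2a,
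\end{equation}
with $C_\Lambda$ independent of $x'$ and $t$.

\medskip
\underline{\textit{Step 4.} Conclusion.}
Integrating \eqref{near} and \eqref{far}, we find
\[
P(t)\le\frac{C_0^2}{\Lambda}\,Q(t)+C_\Lambda t^2.
\]
By \eqref{gain}, $\limsup_{t\to0}P(t)/Q(t)\le C_0^2/\Lambda$. Since $\Lambda$ is arbitrary and $C_0$ does not depend on it, the limit is zero.
\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem~\ref{main}]
Since $N\ge3$, the set $\Omega\cap\Gamma$ is infinite. Given $m$, choose $m$ disjoint balls centered at points of this set. By Proposition~\ref{local}, each contains the support of a destabilizing function. Proposition~\ref{criterion} completes the proof.
\end{proof}

\subsection{The case $q<p=2$}

Here the cost is exactly quadratic, and no gradient estimate is needed.

\begin{prop}\label{localLE}
Under the assumptions of Theorem~\ref{LE}, for every $m$ there are $m$ destabilizing functions with pairwise disjoint supports.
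\end{prop}

\begin{proof}
Let $\varphi$ be even, Lipschitz and supported in a neighborhood of $x_0\in\Omega\cap\Gamma$ on which \eqref{sing} holds. We have $D_2(\nabla u,t\nabla\varphi)=t^2|\nabla\varphi|^2$. By \eqref{DF}, monotone convergence and \eqref{sing},
\[
\liminf_{t\to0}\frac{\lambda_*}{t^2}\int_\Omega D_q(u,t\varphi)\ge c_*\int_\Omega\frac{\varphi^2}{r^2},
\]
with $c_*>0$ independent of $\varphi$. So $\varphi$ is destabilizing whenever
\begin{equation}\label{hardy}
\int_\Omega|\nabla\varphi|^2<c_*\int_\Omega\frac{\varphi^2}{r^2}.
\end{equation}

If $N\ge3$, take radial bump functions with disjoint supports, centered at $m$ points of $\Gamma$ close to $x_0$ and positive at their centers. For each of them the right-hand side of \eqref{hardy} is infinite.

If $N=2$, take $\varphi=f(\log r)$. Then \eqref{hardy} becomes $\int_\R f'^2<c_*\int_\R f^2$. This holds when $f$ is one arch of a sine function on an interval longer than $\pi/\sqrt{c_*}$. Every half-line $(-\infty,\log r_0)$ contains $m$ disjoint closed intervals of this kind.
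\end{proof}

\begin{proof}[Proof of Theorem~\ref{LE}]
The first assertion follows from Propositions~\ref{criterion} and~\ref{localLE}. The statement about discs and balls then follows from Lemma~\ref{unbounded} below.
\end{proof}

\section{Explicit domains}\label{sec:ex}

A ball is $k$-symmetric for every $k$. The next lemma shows that this gives infinitely many different accumulation points.

\begin{lemma}\label{unbounded}
If $\Omega$ is a ball, then $\lambda_*(k)\to\infty$ as $k\to\infty$.
\end{lemma}

\begin{proof}
By scaling we may take the unit ball. A function $f$ that vanishes at both ends of an interval of length $\pi/k$ satisfies $\norm f_p\le\frac{\pi}{2k}\norm{f'}_p$. Applying this in the variable $\theta$ gives $\norm v_p\le\frac\pi{2k}\norm{\nabla v}_p$ for every odd $v\in X$. Since $\norm v_q\le C\norm v_p$, we get $\lambda_*(k)\ge ck^p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
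Let $J(p)$ denote the right-hand side of \eqref{star}. It is the product of $p^2/2$ and $(p-1)/(1+(p-1)^2)$, both of which are increasing on $[1,2]$. Moreover $J(2)=1$.

For $p<2$, condition \eqref{star} therefore holds for all large $k$. So $(i)$ follows from Theorem~\ref{main} and Lemma~\ref{unbounded}. A cube is $4$-symmetric and $J(3/2)=9/20<9/16$, which gives $(ii)$. Boxes and ellipsoids are $2$-symmetric and $J(13/10)=507/2180<1/4$, which gives $(iii)$.

Finally, the variational eigenvalues form a sequence that tends to $+\infty$, so only finitely many of them lie below $\lambda_*$. All but finitely many of the eigenvalues given by Theorem~\ref{main} are therefore not variational.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{main} uses $N\ge3$ only to have infinitely many points on the axis. In the plane, Proposition~\ref{local} still gives one destabilizing function, which is not enough for Proposition~\ref{criterion}. For $q=p>2$ the weight $|u|^{p-2}$ is locally bounded, and the mechanism used here is absent.
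\end{remark}

\begin{thebibliography}{99}\small

\bibitem{An} A. Anane, Simplicit\'e et isolation de la premi\`ere valeur propre du $p$-laplacien avec poids, \emph{C. R. Acad. Sci. Paris S\'er. I} 305 (1987), 725--728.

\bibitem{ADS} T. V. Anoop, P. Dr\'abek, S. Sasi, On the structure of the second eigenfunctions of the $p$-Laplacian on a ball, \emph{Proc. Amer. Math. Soc.} 144 (2016), 2503--2512.

\bibitem{Ar} G. Aronsson, Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$, \emph{Manuscripta Math.} 56 (1986), 135--158.

\bibitem{BR} P. A. Binding, B. P. Rynne, Variational and non-variational eigenvalues of the $p$-Laplacian, \emph{J. Differential Equations} 244 (2008), 24--39.

\bibitem{Bo} V. Bobkov, Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist, preprint, 2026 (cited from memory; not used in the proofs).

\bibitem{BD} V. Bobkov, P. Dr\'abek, On some unexpected properties of radial and symmetric eigenvalues and eigenfunctions of the $p$-Laplacian on a disk, \emph{J. Differential Equations} 263 (2017), 1755--1772.

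\bibitem{BF1} L. Brasco, G. Franzina, A pathological example in nonlinear spectral theory, \emph{Adv. Nonlinear Anal.} 8 (2019), 707--714.

\bibitem{BF2} L. Brasco, G. Franzina, An overview on constrained critical points of Dirichlet integrals, \emph{Rend. Semin. Mat. Univ. Politec. Torino} 78 (2020), 7--50.

\bibitem{Cl} D. C. Clark, A variant of the Lusternik--Schnirelman theory, \emph{Indiana Univ. Math. J.} 22 (1972), 65--74.

\bibitem{DB} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 7 (1983), 827--850.

\bibitem{DM} P. Dr\'abek, R. Man\'asevich, On the closed solution to some nonhomogeneous eigenvalue problems with $p$-Laplacian, \emph{Differential Integral Equations} 12 (1999), 773--788.

\bibitem{FHTT} J. Fleckinger, J. Hern\'andez, P. Tak\'a\v c, F. de Th\'elin, Uniqueness and positivity for solutions of equations with the $p$-Laplacian, in \emph{Reaction Diffusion Systems (Trieste, 1995)}, Dekker, 1998, 141--155.

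\bibitem{GP} J. Garc\'ia Azorero, I. Peral Alonso, Existence and nonuniqueness for the $p$-Laplacian: nonlinear eigenvalues, \emph{Comm. Partial Differential Equations} 12 (1987), 1389--1430.

\bibitem{Ka} R. Kajikiya, A critical point theorem related to the symmetric mountain pass lemma and its applications to elliptic equations, \emph{J. Funct. Anal.} 225 (2005), 352--370.

\bibitem{Kr} I. N. Krol', The behavior of the solutions of a certain quasilinear equation near zero cusps of the boundary, \emph{Trudy Mat. Inst. Steklov.} 125 (1973), 140--146.

\bibitem{Le} A. L\^e, Eigenvalue problems for the $p$-Laplacian, \emph{Nonlinear Anal.} 64 (2006), 1057--1099.

\bibitem{LN} J. L. Lewis, K. Nystr\"om, Boundary behavior and the Martin boundary problem for $p$ harmonic functions in Lipschitz domains, \emph{Ann. of Math.} 172 (2010), 1907--1948.

\bibitem{Li} P. Lindqvist, A nonlinear eigenvalue problem, in \emph{Topics in Mathematical Analysis}, World Scientific, 2008, 175--203.

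\bibitem{MSS} S. McCurdy, A. Salda\~na, D. Schiera, On Neumann $p$-Laplacian Lane--Emden equations and their asymptotic relationship with relative isoperimetric problems, arXiv:2606.08222, 2026.

\bibitem{PW} E. Parini, T. Weth, Existence, unique continuation and symmetry of least energy nodal solutions to sublinear Neumann problems, \emph{Math. Z.} 280 (2015), 707--732.

\bibitem{Sa} S. Sakaguchi, Concavity properties of solutions to some degenerate quasilinear elliptic Dirichlet problems, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 14 (1987), 403--421.

\bibitem{ST} N. Soave, S. Terracini, The nodal set of solutions to some elliptic problems: sublinear equations, and unstable two-phase membrane problem, \emph{Adv. Math.} 334 (2018), 243--299.

\bibitem{To} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, \emph{J. Differential Equations} 51 (1984), 126--150.

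\bibitem{Tr} N. S. Trudinger, On Harnack type inequalities and their application to quasilinear elliptic equations, \emph{Comm. Pure Appl. Math.} 20 (1967), 721--747.

\bibitem{Wi} M. Willem, \emph{Minimax Theorems}, Birkh\"auser, 1996.

\end{thebibliography}

\end{document}
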